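\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\aZp}{\overline{\mathbb{Z}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\rhob}{\bar\rho}
\newcommand{\rb}{\bar r}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Serre's conjecture in level 1 modulo $p^m$]
{Serre's conjecture modulo powers of $p$ for 2-dimensional representations of $G_\Q$ unramified outside $p$}
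\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the level one case of Serre's conjecture to congruences modulo prime powers. Given $p$ and $m$, there is an $n$ with the following property. If $\rho:G_\Q\to\GL_2(\aZp/p^n)$ is residually odd and irreducible, unramified outside $p$, and crystalline of some weight $k$ at $p$, then $\rho$ mod $p^m$ arises from an eigenform in $S_k(\SL_2(\Z))$. It also arises from a level one eigenform whose weight is bounded in terms of $p$ and $m$. For $p\geq17$ we show that the level one eigenforms of all weights fall into finitely many classes modulo $p^m$, as conjectured by Kiming, Rustom and Wiese. The new ingredient is a localisation property of eigenvectors in large symmetric powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and an embedding $\overline\Q\hookrightarrow\overline\Q_p$, and consider a representation $\rho:G_\Q\to\GL_2(\aZp/p^n)$ with open kernel. We say that $\rho$ is \emph{of Serre type} if its reduction $\rhob$ over $\overline\F_p$ is odd and irreducible, and \emph{of level one} if it is unramified outside $p$. It is \emph{crystalline of weight} $k\geq2$ if $\rho|_{G_{\Q_p}}$ is the reduction of a lattice in a crystalline representation with Hodge--Tate weights $(0,k-1)$. This is a local condition, and $\rho$ is not assumed to lift to characteristic $0$.

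We say that $\rho$ \emph{arises} from a newform $f$ if it is the reduction of a lattice in the representation $\rho_f$ attached to $f$. Eigenforms are always normalised, cuspidal and of characteristic $0$. A representation arising from an eigenform in $S_k(\SL_2(\Z))$ is of level one and crystalline of weight $k$. We prove a converse.

\subsection{The main result}

\begin{theorem}\label{main}
For every prime $p$ and every $m\geq1$ there are integers $n\geq m$ and $k_0$ with the following property. Let $\rho:G_\Q\to\GL_2(\aZp/p^n)$ be of Serre type, of level one, and crystalline of some weight $k\geq 2$. Then $\rho$ mod $p^m$ arises from an eigenform in $S_k(\SL_2(\Z))$. It also arises from an eigenform in $S_{k'}(\SL_2(\Z))$ for some $k'\leq k_0$.
\end{theorem}

Over $\overline\F_p$ the local condition always holds for some $k$, and the corresponding statement is Khare's theorem \cite{Kh}. Khare and Wintenberger \cite{KW}, with Kisin, then proved Serre's conjecture in all levels. For recent work over a real quadratic field see \cite{DP}. In characteristic $0$ the corresponding statement is a case of the Fontaine--Mazur conjecture, which is also a theorem \cite{KiFM,Em,PaBM,HT,Pan}. We use both results.

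For a \emph{single} weight $k$, the first assertion of Theorem \ref{main} follows from the Fontaine--Mazur conjecture and the finiteness of a deformation ring, with an $n$ that depends on $k$. What is new is that one $n$ serves for all weights, and that the weight can be bounded. The local condition cannot be dropped, and one cannot always take $n=m$ (Section \ref{refine}).

Earlier results on representations modulo $p^m$ are of two other kinds. One can add primes to the level, as do Khare--Ramakrishna \cite{KR} and Camporino--Pacetti \cite{CP}. Or one can accept a homomorphism from a Hecke algebra to $\aZp/p^m$, which need not lift to an eigenform; see \cite{CKW} for the distinction. Which systems of eigenvalues are $p$-adic limits of eigenforms of fixed level was studied by Coleman and Stein \cite{CS}. In level one we find that the question is local.

\begin{cor}\label{limit}
Let $\rho:G_\Q\to\GL_2(\aZp)$ be continuous, odd, residually irreducible and unramified outside $p$. Then $\rho$ is a $p$-adic limit of representations attached to level one eigenforms if and only if $\rho|_{G_{\Q_p}}$ is a $p$-adic limit of crystalline representations with Hodge--Tate weights of the form $(0,k-1)$, $k\geq2$.
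\end{cor}

It is classical that there are only finitely many eigenforms of a given level over $\overline\F_p$. Kiming, Rustom and Wiese \cite{KRW} conjectured the same for the reductions of eigenforms modulo $p^m$. The proof of Theorem \ref{main} gives the following, with no condition on the residual representation.

\begin{cor}\label{finite}
Let $p\geq17$ and $m\geq1$. The $q$-expansions of the eigenforms in $S_k(\SL_2(\Z))$, as $k$ varies, have only finitely many reductions modulo $p^m\aZp$.
\end{cor}

The method is not confined to level one.

\begin{theorem}\label{levels}
Let $p\geq17$, and let $S$ be a finite set of primes containing $p$. Let $\rhob:G_\Q\to\GL_2(\overline\F_p)$ be odd and unramified outside $S$. Assume that $\rhob|_{G_{\Q(\mu_p)}}$ is irreducible and that the semisimplification of $\rhob|_{I_p}$ is not scalar. For every $m$ there are $n\geq m$ and $k_0$ with the following property. If $\rho:G_\Q\to\GL_2(\aZp/p^n)$ lifts $\rhob$, is unramified outside $S$ and is crystalline of weight $k$, then $\rho$ mod $p^m$ arises from a newform of weight $k$, and from one of weight at most $k_0$. The levels of both are divisible only by primes in $S\setminus\{p\}$.
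\end{theorem}

The closest work we know on crystalline deformation rings of unbounded weight is the proof of the ghost conjecture by Liu, Truong, Xiao and Zhao \cite{LTXZ}, and its application to counting components by Bao, Bergdall and Levin \cite{BBL}. Those results concern slopes, for generic reducible $\rhob|_{G_{\Q_p}}$. We do not use them, but we follow these authors in treating a module of Pa\v sk\=unas as a local space of automorphic forms, and we follow \cite{LTXZ} in computing in a basis of monomials.

\subsection{Sketch of proof}

Inside the local deformation space, the global deformations lie on a hypersurface $h=0$. The crystalline points of each weight form a curve, whose multiplicity grows with the weight. We show that the crystalline points of \emph{all} weights at which $h$ is small lie in finitely many small balls (Proposition \ref{local}). A connected piece of a crystalline curve on which $h$ is small is then trapped in one ball. This lets us move $\rho$ a short distance to a global crystalline representation, which is modular.

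The local statement is proved in four steps.
\begin{itemize}
\item A function $T$ on the deformation space acts on a space built from $\Sym^{k-2}$. In the basis of monomials its matrix decays away from the diagonal.
\item Mod $p$ representations of $\GL_2(\Q_p)$ are small. This forces a linear recurrence on the coordinates of every vector.
\item The recurrence lets us cut an approximate eigenvector down to $O(N)$ coordinates, at the cost of an error $p^{-\eta N}$.
\item An induction on the radius of a disc turns this into a bound for the resolvent of $T$ that is independent of $k$.
\end{itemize}
The third step uses Cramer's rule on a box, and interpolation in the position of the box. This device comes from the theory of Anderson localisation, in particular from Jitomirskaya \cite{Ji}.

\section{Crystalline points}\label{points}

Let $O$ be the ring of integers of a large finite extension of $\Q_p(\sqrt p)$, with uniformiser $\varpi$ and residue field $\F$. We normalise $|p|=1/p$. Let $\chi$ be the cyclotomic character and $\omega$ its reduction. A character congruent to $1$ has a unique square root congruent to $1$, and that is the root we always take.

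\subsection{The local statement}

Fix a semisimple $\rb:G_{\Q_p}\to\GL_2(\F)$ such that
\begin{equation}\tag{$*$}
\begin{gathered}
\rb|_{I_p}\text{ is not scalar, and either }p\geq17,\\
\text{or }p\geq11\text{ and }\rb|_{I_p}\text{ is a twist of }1\oplus\omega.
\end{gathered}
\end{equation}
Let $\psi$ be the Teichm\"uller lift of $\det\rb$, and $R$ the pseudodeformation ring of $\rb$ with determinant $\psi$. A \emph{crystalline point of weight $k$} is a homomorphism $x:R\to\aZp$ given by the trace of $V\otimes(\psi/\det V)^{1/2}$, where $V$ is crystalline with Hodge--Tate weights $(0,k-1)$ and has semisimplified reduction $\rb$.

We define a representation $\rb'$ and a curve $\cC\subset\mathrm{Spec}\,R/\varpi$.

If $\rb$ is irreducible, put $\rb'=\rb$. Each Serre weight $\Sym^a\otimes\det^c$ of $\rb$ determines a crystalline deformation ring, with Hodge--Tate weights $(c,c+a+1)$ and fixed determinant. Let $\cC$ be the union of the special fibres of these rings.

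If $\rb=\chi_1\oplus\chi_2$, order the characters so that $\chi_1\chi_2^{-1}|_{I_p}=\omega^{a+1}$ with $1\leq a\leq p-3$. Thus $a=p-3$ if $p<17$. Let $\rb'$ be the unique non-split extension with subrepresentation $\chi_1$ and quotient $\chi_2$. The deformation ring of $\chi_1$ is $O[[X,Z]]$, where $X$ records the restriction to inertia and $Z$ the value at Frobenius. It receives a map from $R$. Let $\cC$ be the image of the curve $\varpi=X=0$.

We call $h\in\fm_R$ \emph{transversal} if it vanishes identically on no irreducible component of $\cC$.

\begin{prop}\label{local}
Let $h$ be transversal.

(i) For each $k$, the Zariski closure of the set of crystalline points of weight $k$ is finite over $O[[h]]$.

(ii) Let $T\in R$ and $\delta>0$. There are $\vep>0$ and a finite set $\Phi\subset\aZp$ such that $x(T)$ is within $\delta$ of $\Phi$ for every crystalline point $x$, of any weight, with $|x(h)|\leq\vep$.
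\end{prop}

The proof is completed in Section \ref{endlocal}.

\subsection{The module of Pa\v sk\=unas}

Put $G=\GL_2(\Q_p)$ and $K=\GL_2(\Z_p)$. Write $\Ind$ for smooth induction to $G$ from the upper triangular subgroup, $\alpha$ for the character $\omega\otimes\omega^{-1}$, and $\xi^s$ for the Weyl conjugate of a character $\xi$.

The ring $R$ is the deformation ring of $\rb'$ with determinant $\psi$. Pa\v sk\=unas attaches to $\rb'$ a projective envelope $P$. It is a compact $R$-module with a commuting action of $G$ and a central character. For a continuous representation $\Theta$ of $K$ on a finitely generated $O$-module, with the opposite central character, put $P(\Theta)=(P\otimes_O\Theta)_K$. We use the following facts from \cite{PaIm} and \cite[\S\S5--6]{PaBM}; see also \cite[\S4]{CEG}.

\begin{enumerate}
\item[(P1)] $P$ is finitely generated over $R[[K]]$. It is projective among compact $O[[K]]$-modules with its central character, so $P(-)$ is exact.
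\item[(P2)] The Pontryagin dual $\kappa$ of $P/\fm_RP$ has finite length. If $\rb$ is irreducible, $\kappa$ is irreducible and supersingular. Otherwise its constituents are a principal series $\Ind\,\xi$ whose $K$-socle is the unique Serre weight of $\rb'$ (a twist of $\Sym^a$), the infinite-dimensional constituent of $\Ind(\xi^s\alpha)$, and possibly some characters.
\item[(P3)] For $\Theta$ irreducible over $\F$, the module $P(\Theta)$ is zero unless $\Theta$ is a Serre weight of $\rb'$. In that case it is Cohen--Macaulay of dimension $1$ and supported on $\cC$.
\item[(P4)] For each $k$ there is a twist $\Theta_k$ of $\Sym^{k-2}O^2$ by a character of the determinant such that every irreducible crystalline point of weight $k$ lies in the support of $P(\Theta_k)$.
\end{enumerate}
In the references (P4) is stated with a crystalline determinant. Twisting $P$ by a character gives the form above.

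\subsection{A relation for the torus}

Let $\Gamma\subset\SL_2(\Z_p)$ be the group of matrices that are upper triangular unipotent mod $p$. Let $H\subset K$ be the group of diagonal matrices with Teichm\"uller entries. Put $\Lambda=O[[\Gamma]]$, with augmentation ideal $\fn$, and $t=\mathrm{diag}(1+p,(1+p)^{-1})$. Set
\[
(d,\nu)=(4,p-2)\ \text{ if }p\geq17,\qquad (d,\nu)=(2,p-3)\ \text{ if }p=11,13.
\]
In all cases
\begin{equation}\label{eta}
\sigma:=\frac12-\frac d\nu>0,\qquad \eta:=\frac{\sigma(p-1)}2-\frac{4d}{p-1}>0.
\end{equation}
Indeed $\eta=\frac9{20},\frac{17}{15},\frac{13}{15}$ for $p=11,13,17$, and $\eta$ increases with $p$ from then on.

\begin{lemma}\label{relation}
The module $P$ is generated over $R[[\Gamma]]$ by two $H$-eigenvectors $m_1,m_2$. There are monic polynomials $f_1,f_2$ of degree $d$ over $R$ with
\[
f_j(t-1)\,m_j\in\fn^\nu P\qquad(j=1,2).
\]
\end{lemma}

\begin{proof}
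For the first assertion we need $\dim\kappa^\Gamma\leq2$. For supersingular $\kappa$ this is due to Breuil \cite{Br}. In the reducible case write characters of $H$ as pairs of exponents. After a twist, $\xi|_H=(0,a)$. By (P3) the $K$-socle of $\kappa$ involves only one weight, so by Frobenius reciprocity $H$ acts on $\kappa^\Gamma$ only through $(0,a)$ and $(a,0)$. On the $\Gamma$-invariants of the constituents other than $\Ind\,\xi$, it acts through $(a+1,-1)$, $(-1,a+1)$ or powers of $\det$. These are different characters, since $1\leq a\leq p-3$. Hence $\dim\kappa^\Gamma\leq\dim(\Ind\,\xi)^\Gamma=2$.

Next we claim that a character of $H$ which occurs in $\kappa^\Gamma$ occurs at most $d$ times in $\kappa[\fn^\nu]$. By left exactness we may count in each constituent separately. The one-dimensional constituents contribute nothing, as we have just seen.

Call a smooth representation $W$ of $\Gamma H$ a \emph{string} if its restriction to the upper or to the lower unipotent subgroup $U$ of $\Gamma$ is $C^\infty(U,\F)$. The characters of $H$ in $W[\fn^i]$, counted with multiplicity, are then among $i$ consecutive terms of a progression with ratio $\alpha^{\pm1}$. They are distinct if $i\leq p-1$. By the Bruhat decomposition $\Ind\,\xi$ is a sum of two strings, with progressions
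\[
\xi,\ \xi\alpha,\ \xi\alpha^2,\dots\qquad\text{and}\qquad \xi^s,\ \xi^s\alpha^{-1},\ \xi^s\alpha^{-2},\dots
\]
A twist of the Steinberg representation is the quotient of a sum of two strings by a $\Gamma$-fixed line. A supersingular representation is the quotient of a sum of four strings by a space of $\Gamma$-fixed vectors \cite{PaExt}. For each infinite-dimensional constituent $\pi$, therefore, $\pi[\fn^\nu]$ is a subquotient of the $\fn^{\nu+1}$-torsion of its strings. By (P2) there are four strings in all. This proves the claim for $p\geq17$.

If $p<17$ then, after a twist, $\xi|_H=\alpha$ and $\xi^s\alpha|_H=1$, and we must count $\alpha^{\pm1}$. The exponents of $\alpha$ in $(\Ind\,\xi)[\fn^{p-3}]$ are among $\pm1,\dots,\pm(p-3)$. Those in $\Ind(\xi^s\alpha)[\fn^{p-2}]$ are among $0,0,\pm1,\dots,\pm(p-3)$. Modulo $p-1$, each of $1$ and $-1$ occurs once in each list. This proves the claim.

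By Nakayama's lemma, the $H$-eigenspace of $P/\fn^\nu P$ containing $m_j$ is generated over $R$ by $d$ elements. The element $t-1$ acts $R$-linearly on it, and the Cayley--Hamilton theorem gives $f_j$.
\end{proof}

\begin{lemma}\label{free}
If $h$ is transversal, then $M=P/hP$ is free of finite rank over $\Lambda$, and $P\to M$ has a $\Lambda$-linear $H$-equivariant section.
\end{lemma}

\begin{proof}
By (P1), $P$ is projective over $\Lambda$, and $P/(\varpi,\fn)P$ has a finite filtration by modules $P(\Theta)$ with $\Theta$ irreducible. By (P3), $h$ is injective on $P/(\varpi,\fn)P$ with finite cokernel. A map of compact projective modules over the local ring $\Lambda$ which is injective modulo the maximal ideal is split injective. So $M$ is projective and finitely generated, hence free. Average a section over $H$.
\end{proof}

\section{Three lemmas}

Fix a transversal $h$, the module $M=P/hP$, and $T\in R$. Constants may depend on these.

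\subsection{Monomials}

For $w\geq0$ and $c\in\Z/(p-1)$ let $V_{w,c}$ be the representation $\Sym^w\otimes\det^c$ of $\Gamma H$. Conjugating by a diagonal matrix, we write the elements of $\Gamma$ as
\[
g=\begin{pmatrix}a&\sqrt p\,b\\ \sqrt p\,b'&a'\end{pmatrix},\qquad a,a'\in1+p\Z_p,\quad b,b'\in\Z_p.
\]
We declare the monomials $e_0,\dots,e_w$ in the new coordinates to be orthonormal. The character of $H$ on $e_i$ determines $i$ mod $p-1$. We have $te_i=(1+p)^{2i-w}e_i$ and
\begin{equation}\label{action}
ge_i=a^ia'^{\,w-i}\sum_{r,s\geq0}\binom ir\binom{w-i}s\Big(\frac{\sqrt p\,b'}a\Big)^r\Big(\frac{\sqrt p\,b}{a'}\Big)^se_{i-r+s}.
\end{equation}
So the matrix entries of any $\beta\in\Lambda$ lie in $O$ and satisfy
\begin{equation}\label{band}
|\beta(i,i')|\leq p^{-|i-i'|/2}.
\end{equation}
For $0\leq i'\leq w$ we put $\beta(i,i')=0$ when $i\notin[0,w]$.

We also need the entries to be analytic along each diagonal. If $\beta\in\fn^\nu$, there are elements $\beta_l$ ($l\in\Z$) of the Tate algebra $O\langle\theta\rangle$ such that $\beta(i+l,i)=\beta_l(i)$ for $0\leq i\leq w$, and whose Gauss norms satisfy
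\begin{equation}\label{gauss}
|\beta_l|\leq\min\big(p^{-\nu/2},\ p^{-d-\sigma|l|}\big).
\end{equation}
To see this, let $0\leq\sigma'\leq\frac12-\frac1{p-1}$. Sequences $(\beta_l)$ compose by the rule $(\beta\beta')_l(\theta)=\sum_{l'}\beta_{l-l'}(\theta+l')\beta'_{l'}(\theta)$, and the norm $\sup_l|\beta_l|p^{\sigma'|l|}$ is submultiplicative. We have $a^\theta a'^{\,w-\theta}\in1+pO\langle\theta\rangle$, and $v_p(r!s!)\leq(r+s-1)/(p-1)$ for $r+s\geq1$. So (\ref{action}) attaches to $g-1$ a sequence of norm at most $p^{-(1/2-\sigma')}$. An element of $\fn^\nu$ is a convergent $O$-linear combination of products of at least $\nu$ elements $g-1$. Taking $\sigma'=0$ and $\sigma'=\sigma$ gives (\ref{gauss}).

For a complete valued field $L\supset\Cp$, consider the space
\[
E=E_{w,c}=\mathrm{Hom}_{\Lambda[H]}(M,V_{w,c}\otimes L),\qquad\|v\|=\sup_{u\in M}\|v(u)\|.
\]
The ring $R$ acts on $E$ by operators of norm at most $1$. Fix a $\Lambda$-basis $(u_s)$ of $M$ consisting of $H$-eigenvectors. Then $E$ has orthonormal coordinates $v(u_s)_i$, where $i$ runs over those indices for which $e_i$ and $u_s$ have the same character. We call $i$ the \emph{position} of this coordinate, and write $|v|_i$ for the largest absolute value of a coordinate in position $i$. Since $T$ acts on $M$ by a matrix over $\Lambda$, its matrix on $E$ has entries in $O$ and satisfies (\ref{band}).

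We say that $\lambda\in L$ is an \emph{$\vep$-eigenvalue}, with \emph{$\vep$-eigenvector} $v\neq0$, if $\|(T-\lambda)v\|\leq\vep\|v\|$.

\subsection{Localisation}

\begin{lemma}\label{localise}
There is an integer $C$, and for each $N\geq1$ there is $\vep_N>0$, such that the following holds for all $w,c,L$. If $\lambda$ is an $\vep_N$-eigenvalue on $E$, then it has a $p^{-\eta N}$-eigenvector with at most $CN$ non-zero coordinates, whose positions lie in an interval of length at most $CN$.
\end{lemma}

\begin{proof}
For an ideal $\fa$ of $R$, write $\|\fa v\|$ for the maximum of $\|rv\|$ over $r\in\fa$.

\emph{A linear system.} For $j=1,2$ and $i\in\Z$ consider the functional $\phi_{j,i}(v)=v(m_j)_i$. It vanishes unless $0\leq i\leq w$ and $i$ lies in one residue class $i_j$ mod $p-1$. A \emph{site} is a pair $(j,i)$ with $i\in\Z$ in that class. Let $R$ act on functionals by $(r\phi)(v)=\phi(rv)$.

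By Lemma \ref{relation}, $f_j(t-1)m_j$ is a finite sum in $M$ of terms $\beta rm_{j'}$ with $\beta\in\fn^\nu$ and $r\in R$. Apply $v$ and take coordinates. For every site $x=(j,i)$ we get
\begin{equation}\label{system}
f_j\big((1+p)^{2i-w}-1\big)\,\phi_x=\sum_{y}B_{xy}\,\phi_y.
\end{equation}
Here, for $y=(j',i')$, the element $B_{xy}\in R$ is a fixed $R$-linear combination of values $\beta_{i-i'}(i')$ of power series satisfying (\ref{gauss}).

Let $\fa_j$ be the ideal generated by the coefficients of $g_j(X)=f_j(pX)$, and put $\fa=\fa_1\fa_2$. Since $f_j$ is monic, $p^d\in\fa_j$. So (\ref{gauss}) tells us two things. The power series defining $B_{xy}$ has coefficients in $\varpi\fa_j$, because $\nu/2>d$. And $B_{xy}$ is an element of $\fa_j$ times a scalar of absolute value at most $p^{-\sigma|i-i'|}$.

\emph{Determinants.} For $s\in\Z$, the \emph{box} $s$ is the set of the $2N$ sites with $s(p-1)\leq i<(s+N)(p-1)$. Let $\Delta_s\in\fa^N$ be the determinant of the system (\ref{system}) restricted to this box. Put
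\[
D=2dN,\qquad\fb=\fa^{ND+N}.
\]
We claim that, for any $s_0\in\Z$,
\begin{equation}\label{unity}
D!\,\fb\subset\sum_{s=s_0}^{s_0+D}\fa^{ND}\Delta_s.
\end{equation}
There is a restricted power series $\Delta(\theta)$ over $R$ with $\Delta(s)=\Delta_{s_0+s}$. We have $(1+p)^{2\theta-w}-1\equiv p(2\theta-w)$ mod $p^2$. Hence, coefficient by coefficient,
\[
\Delta(\theta)\equiv F(\theta):=\prod_{(j,i)\in\text{box }s_0}g_j\big(2i-w+2(p-1)\theta\big)\pmod{\varpi\fa^N}.
\]
The polynomial $F$ has degree at most $D$. Write $\mathfrak c(f)$ for the ideal generated by the coefficients of a polynomial $f$. The factor of $F$ indexed by $(j,i)$ has $\mathfrak c=\fa_j$, because $2(p-1)$ is a unit. The Dedekind--Mertens lemma says that $\mathfrak c(f)^D\mathfrak c(fg)=\mathfrak c(f)^{D+1}\mathfrak c(g)$ if $\deg g\leq D$. Applied once for each factor, it gives $\fa^{ND}\mathfrak c(F)=\fb$.

Expand $\Delta$ and $F$ in the polynomials $\theta(\theta-1)\cdots(\theta-l+1)$, and let $\mathfrak d$ be the ideal generated by the coefficients of $\Delta$ with $0\leq l\leq D$. The coefficients of $F$ in this basis still generate $\mathfrak c(F)$. So $\fb=\fa^{ND}\mathfrak d+\varpi\fb$, and $\fb=\fa^{ND}\mathfrak d$ by Nakayama's lemma. Finally, $l!$ times the $l$th coefficient of $\Delta$ is an integral combination of $\Delta(0),\dots,\Delta(l)$. This proves (\ref{unity}).

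\emph{Cramer's rule.} Let $\mathbf A$ be the matrix of the system on box $s$. For $x$ in the box,
\[
\Delta_s\phi_x=\sum_{y\text{ in the box}}\ \sum_{z\text{ outside}}\mathrm{adj}(\mathbf A)_{xy}B_{yz}\,\phi_z.
\]
Expand the cofactor. Each resulting term of $\mathrm{adj}(\mathbf A)_{xy}B_{yz}$ has one factor from every row of the box. Among these factors is a chain $B_{xx_1}B_{x_1x_2}\cdots B_{yz}$ leading from $x$ to $z$. The term is therefore an element of $\fa^N$ times a scalar of absolute value at most $p^{-\sigma l}$, where $l$ is the distance between the positions of $x$ and $z$.

Let $\gamma_s\in\frac12+\Z$ be the midpoint of the interval of positions of the box. We obtain, for all $v\in E$, all $i$, and $u=m_1,m_2$,
\begin{equation}\label{dip}
|(\Delta_sv)(u)_i|\leq p^{-\sigma(p-1)N/2+\sigma|i-\gamma_s|}\,\|\fa^Nv\|.
\end{equation}
(For $i$ outside the box this is trivial.) Replacing $v$ by $rv$ gives (\ref{dip}) for $u=rm_j$. By (\ref{band}) and $\sigma\leq\frac12$, it then holds for all $u\in M$.

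\emph{Cutting.} Let $v$ be an $\vep_N$-eigenvector of norm $1$ for $\lambda$, where
\[
\vep_N=p^{-\sigma(p-1)N/2-4d(ND+N)}.
\]
Put $\mu=\|\fb^2v\|$. As $p^{2d}\in\fa$, we have $\vep_N\leq p^{-\sigma(p-1)N/2}\mu$. Choose $r_0\in\fb^2$ and a position $i_0$ with $|r_0v|_{i_0}=\mu$.

Apply (\ref{unity}) to the $D+1$ nearest boxes lying wholly to the left of $i_0$, and also to the $D+1$ nearest lying wholly to the right. This writes $(D!)^2r_0$ as a sum of elements of ideals $\fa^{2ND}\Delta_s\Delta_{s'}$, with $s$ on the left and $s'$ on the right. One summand $r$ satisfies
\[
|rv|_{i_0}\geq|D!|^2\mu\geq p^{-4dN/(p-1)}\mu.
\]
Since $\fa^{2ND+N}\Delta_s$ and $\fa^{2ND+N}\Delta_{s'}$ lie in $\fb^2$, (\ref{dip}) gives
\[
|rv|_i\leq p^{-\sigma(p-1)N/2+\sigma|i-\gamma|}\mu\qquad\text{for all }i\text{ and for }\gamma=\gamma_s,\gamma_{s'}.
\]
Let $\Pi$ be the projection onto the coordinates with position between $\gamma_s$ and $\gamma_{s'}$, and put $v'=\Pi rv$. This interval contains $i_0$ and has length $O(N)$. A non-zero entry of $T\Pi-\Pi T$ joins positions $i,i'$ on opposite sides of one of the two points $\gamma$, so it has absolute value at most $p^{-|i'-\gamma|/2}$. Hence both terms of
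\[
(T-\lambda)v'=(T\Pi-\Pi T)rv+\Pi r(T-\lambda)v
\]
have norm at most $p^{-\sigma(p-1)N/2}\mu$. On the other hand $\|v'\|\geq p^{-4dN/(p-1)}\mu$. By (\ref{eta}), $v'$ is a $p^{-\eta N}$-eigenvector.
\end{proof}

\subsection{The resolvent}

For $\lambda\in\Cp$ and $\delta\in p^\Q$, let $|\cdot|_{\lambda,\delta}$ be the Gauss norm on rational functions attached to the closed disc with centre $\lambda$ and radius $\delta$. The entries of $(T-x)^{-1}$ on $E_{w,c}$ are rational functions of $x$. Let $\mathcal R(\delta)$ be the supremum of their norms $|\cdot|_{\lambda,\delta}$, over all $w$, $c$ and $\lambda$.

\begin{lemma}\label{resolvent}
$\mathcal R(\delta)$ is finite for every $\delta\in p^\Q$.
\end{lemma}

\begin{proof}
If $\delta>1$ then $\mathcal R(\delta)\leq1$, since $\|T\|\leq1$. Fix a rational number $\tau$ with $0<\tau<\eta/C$. It is enough to show that if $\mathcal R(\delta)$ is finite, then so is $\mathcal R(\delta')$, where $\delta'=p^{-\tau}\delta$. Choose $N$ with
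\begin{equation}\label{choice}
\mathcal R(\delta)\,p^{-\eta N}<p^{-\tau CN}.
\end{equation}
We show that $\mathcal R(\delta')\leq\vep_N^{-1}$. Suppose that this bound fails for some $w,c,\lambda$.

Let $L_0$ be the completion of $\Cp(x_0)$ for $|\cdot|_{\lambda,\delta}$, and $L_1$ the completion of $L_0(x_1)$ for $|\cdot|_{\lambda,\delta'}$. Then $x_1$ is an $\vep_N$-eigenvalue over $L_1$. Let $v$ be the vector given by Lemma \ref{localise}. Scale it so that $\|v\|=1$ and $\phi(v)=1$ for some coordinate $\phi$.

Choose $b\in\Cp$ with $|b|=\delta$, and put
\[
Y=b(T-x_0)^{-1},\qquad y=b(x_1-x_0)^{-1}.
\]
Then $|y|=1$. Any rational function $f$ satisfies $|f^{(l)}/l!|_{\lambda,\delta}\leq\delta^{-l}|f|_{\lambda,\delta}$. Applied to the resolvent, this gives $\|Y^l\|\leq\delta\mathcal R(\delta)$ for all $l\geq1$.

The $CN+1$ functionals $\phi\circ Y^l$, $0\leq l\leq CN$, are defined over $L_0$. Their restrictions to the coordinate subspace supporting $v$ are linearly dependent. So there is $g\in L_0[X]$, of degree at most $CN$ and of Gauss norm $1$, with $\phi(g(Y)v)=0$. Write $g(X)-g(y)=g_1(X)(X-y)$. Then $g_1$ has integral coefficients, and $Y-y=-b^{-1}yY(T-x_1)$. Therefore
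\[
|g(y)|=|\phi\big((g(Y)-g(y))v\big)|\leq\mathcal R(\delta)\,p^{-\eta N}.
\]

For a lower bound, factor $g$ over an algebraic closure of $L_0$ into terms $aX-a'$ with $\max(|a|,|a'|)=1$. By the definition of the Gauss norm,
\[
|ay-a'|=\delta^{-1}\max\big(|ab-a'(\lambda-x_0)|,\ |a'|\delta'\big).
\]
This is at least $\delta'/\delta$ if $|a'|=1$, and equals $1$ otherwise. So $|g(y)|\geq p^{-\tau CN}$, which contradicts (\ref{choice}).
\end{proof}

\begin{lemma}\label{compact}
For every $\delta>0$ there are $\vep>0$ and a finite set $\Phi\subset\aZp$ such that every $\vep$-eigenvalue $\lambda\in\Cp$, on any $E_{w,c}$, is within $\delta$ of $\Phi$.
\end{lemma}

\begin{proof}
We may assume $\delta\in p^\Q$. Choose $N$ with $p^{\eta N}>\mathcal R(\delta)$ and an integer $e\geq\eta N$, and put $\vep=\vep_N$.

Consider triples $(w,c,J)$, where $J$ is an interval of positions of length at most $CN$. By (\ref{band}), the columns of $T$ with position in $J$ vanish mod $p^e$ at distance more than $2e$ from $J$. The \emph{pattern} of the triple consists of $J$, the list of coordinates within distance $2e$ of $J$, and these columns mod $p^e$, all up to translation of positions. Since $O/p^e$ is finite, there are finitely many patterns. Choose one triple for each, and let $\Phi$ be the set of eigenvalues of $T$ on the chosen spaces.

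An $\vep$-eigenvalue $\lambda$ has a $p^{-\eta N}$-eigenvector supported on some $J$. Translating it, we get a $p^{-\eta N}$-eigenvector for $\lambda$ in one of the chosen spaces. Suppose that $T$ had no eigenvalue on that space within $\delta$ of $\lambda$. Then the maximum principle would give $\|(T-\lambda)^{-1}\|\leq\mathcal R(\delta)<p^{\eta N}$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{local}}\label{endlocal}

A reducible crystalline point factors through $O[[X,Z]]$. It sends $X$ into $p\Z_p$, and to one of at most two values if $k$ is given. By transversality and Weierstrass preparation, the image of $h$ in $O[[X,Z]]$ is a unit times a monic polynomial in $Z$ over $O[[X]]$, of degree $e$ say. This gives (i) for reducible points. If $|x(h)|\leq\vep$, then $Z$ is sent to within $\vep^{1/e}$ of a root of a monic polynomial of degree $e$ over $O$. Such roots form a compact set, which gives (ii) for reducible points.

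For irreducible points, (i) follows from (P4), because $P(\Theta_k)/(\varpi,h)$ is finite by (P3). For (ii), let $x$ be an irreducible crystalline point with $|x(h)|\leq\vep<1$. By (P4) there are $w,c$ and a non-zero continuous $\Gamma H$-equivariant map $v:P\to V_{w,c}\otimes\Cp$ with $v(ru)=x(r)v(u)$ for all $r\in R$. Scale it to have norm $1$, so that $\|v(u)\|\leq\vep$ for $u\in hP$.

Let $\iota:M\to P$ be the section of Lemma \ref{free}. Since $P=\iota(M)\oplus hP$, the element $v\circ\iota$ of $E_{w,c}$ has norm $1$. Since $\iota T-T\iota$ takes values in $hP$, it is an $\vep$-eigenvector for $x(T)$. Now apply Lemma \ref{compact}. \qed

\section{Global deformation rings}\label{global}

Let $\rhob$ be as in Theorem \ref{levels}, or else let $S=\{p\}$ and let $\rhob$ be any odd semisimple representation of level one. Let $\rb$ be the semisimplification of $\rhob|_{G_{\Q_p}}$, and assume $(*)$. We write $\psi$ also for the Teichm\"uller lift of $\det\rhob$. Let $A$ be the ring of pseudodeformations of $\rhob$ that are unramified outside $S$ and have determinant $\psi$. It is a complete Noetherian local $R$-algebra. When $\rhob$ is irreducible it is the usual deformation ring.

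We quote three finiteness theorems. In each, the determinant and a finite set of ramified primes are fixed.
\begin{enumerate}
\item[(F1)] If $\rhob|_{G_{\Q(\mu_p)}}$ is irreducible, the ordinary deformation rings of the twists of $\rhob$ are finite over $O$ (\cite{Wi,TW,Di}, with \cite{KW} for residual modularity). When $\rb$ is irreducible, so are their crystalline deformation rings of weight at most $p+1$ (\cite[II, Theorem 10.1]{KW}, \cite[\S2.2]{KiFM}).
\item[(F2)] The ordinary rings are also finite if $\rhob$ is irreducible, of level one and induced from $\Q(\sqrt{-p})$. Indeed Skinner and Wiles \cite{SW} show that, after a solvable totally real base change, every prime of the nearly ordinary ring is pro-modular. That ring is then finite over the Iwasawa algebra, and finiteness descends to $\Q$ as in \cite[\S2.1]{Kh}.
\item[(F3)] If $\rhob$ is reducible, the ring of its pseudodeformations that are reducible at $p$ is finite over the Iwasawa algebra $O[[X]]$ \cite[\S5.1]{Pan}.
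\end{enumerate}
Here ordinary means having an unramified quotient of rank one at $p$. All three statements use that the characters of a reducible $\rb$ are distinct, which is part of $(*)$. By \cite[Lemma 5.1]{Kh}, an irreducible $\rhob$ of level one that is not covered by (F1) is as in (F2), and its $\rb$ is reducible.

\begin{prop}\label{h}
The ring $A$ is finite over $R$, and the kernel of $R\to A$ contains a transversal element $h$.
\end{prop}

\begin{proof}
We first show that the inverse image of $\cC$ in $\mathrm{Spec}\,A$ is the closed point. This is (F3) if $\rhob$ is reducible, and (F1) if $\rb$ is irreducible. In the remaining case, a one-dimensional prime above $\cC$ would give a deformation over a ring $\F'[[q]]$, with $\F'$ finite, whose trace is not constant. At $p$ its trace is the sum of unramified twists of $\chi_1$ and $\chi_2$. It therefore has a stable line at $p$, and its twist by a power of $\omega$ is ordinary. This contradicts (F1) or (F2).

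In particular $A/\fm_RA$ is finite, so $A$ is finite over $R$. Its support contains no component of $\cC$, and prime avoidance gives $h$.
\end{proof}

\begin{lemma}\label{transfer}
Let $B$ be an $R$-algebra with $B/(y_1,\dots,y_e)\cong A$. Let $b\in B$ and $\delta>0$. There are $\vep>0$ and a finite set $\Phi$ with the following property. If $z:B\to\aZp$ restricts to a crystalline point of $R$, and $|z(y_i)|\leq\vep$ for all $i$, then $z(b)$ is within $\delta$ of $\Phi$.
\end{lemma}

\begin{proof}
By Proposition \ref{h}, the ideal $(y_1,\dots,y_e)$ contains $h$ and an element $b^l+T_1b^{l-1}+\dots+T_l$ with $T_i\in R$. Apply Proposition \ref{local}(ii) to each $T_i$, with $\delta^l$ in place of $\delta$, and take $\vep\leq\delta^l$ small enough for all of them. Then one of finitely many monic polynomials of degree $l$ has absolute value at most $\delta^l$ at $z(b)$. Let $\Phi$ be the set of their roots.
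\end{proof}

\begin{prop}\label{classes}
Consider the newforms $f$ of weight at least $2$, with semisimple residual representation $\rhob$, whose level is divisible only by primes in $S\setminus\{p\}$. For each $m$, the functions $\mathrm{tr}\,\rho_f$ have finitely many reductions mod $p^m$.
\end{prop}

\begin{proof}
The twist $\rho_f\otimes(\psi/\det\rho_f)^{1/2}$ defines a point of $A$ above a crystalline point of $R$. Apply Lemma \ref{transfer}, with $B=A$ and $e=0$, to a finite set of topological generators of $A$. It shows that these points have finitely many reductions mod $p^m$. So do the characters $\det\rho_f$, because the nebentypus takes only finitely many values.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{levels}}

\subsection{Small primes}

We check $(*)$ for an odd irreducible $\rhob$ of level one. By Khare's theorem a twist of $\rhob$ arises from $S_k(\SL_2(\Z))$ with $k\leq p+1$. So $p\geq11$, and for each $p$ there are only finitely many such $\rhob$. The determinant of $\rhob$ is an odd power of $\omega$, so $\rb|_{I_p}$ is not scalar.

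If $p$ is $11$ or $13$, the twist arises from the cusp form of weight $12$. This form is ordinary at both primes, so $\rb|_{I_p}$ is a twist of $1\oplus\omega^{11}$. As $\omega^{11}=\omega^{\pm1}$, condition $(*)$ holds.

It remains to prove the conclusion of Theorem \ref{levels} for a single irreducible $\rhob$ as in Section \ref{global}.

\subsection{The general argument}

Let $R^\square$ be the ring of liftings of $\rhob|_{G_{\Q_p}}$ with determinant $\psi$. A character occurring in $\mathrm{Ad}^0\rhob$ as a subrepresentation is quadratic, and $p>3$, so $H^0(G_\Q,\mathrm{Ad}^0\rhob(1))=0$. Since $\rhob$ is odd, the framed global ring therefore has a presentation over $R^\square$ with $g$ variables and $g+1$ relations, for some $g$ \cite[\S4.1]{KiCDM}. The framed ring is a power series ring in three variables over $A$. Thus
\[
A=B/(y_1,\dots,y_e),\qquad B=R^\square[[x_1,\dots,x_g]],\qquad e=g+4.
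\]

Let $R^\square_k$ be the reduced $O$-flat quotient of $R^\square$ whose points are the liftings $V\otimes(\psi/\det V)^{1/2}$ with $V$ crystalline of weight $k$. It is a twist of a crystalline lifting ring with fixed determinant. So it is zero or equidimensional of relative dimension $4$ \cite{KiPST}. Put $B_k=R^\square_k[[x_1,\dots,x_g]]$. By Propositions \ref{local}(i) and \ref{h}, $B_k/(y_1,\dots,y_e)$ is finite over $O$. Hence $B_k$ is finite over $O[[y_1,\dots,y_e]]$, and it has pure relative dimension $e$ over $O$.

Choose finitely many $b_j\in B$ whose images generate $A$ topologically. Apply Lemma \ref{transfer} to each of them with $\delta=p^{-m}$. Choose $n\geq m$ such that $p^{-n}$ is at most each of the resulting numbers $\vep$. We also take $n$ so large that every character of $\prod_{\ell\in S\setminus\{p\}}\Z_\ell^\times$ modulo $p^n$ agrees modulo $p^m$ with a $\aZp^\times$-valued character of finite order. This is possible because the group has finite $p$-part. The integer $n$ does not depend on any weight.

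Now let $\rho$ be a lift of $\rhob$ modulo $p^n$ which is unramified outside $S$ and crystalline of weight $k$. Its twist $\rho\otimes(\psi/\det\rho)^{1/2}$ defines a homomorphism $B\to A\to\aZp/p^n$. In a suitable basis, the given crystalline lift provides a lift to $\aZp$ of the restriction of this homomorphism to $R^\square$. Lift the images of the $x_i$ arbitrarily. We obtain a point $z_0$ of $B_k$ with $|y_i(z_0)|\leq p^{-n}$ for all $i$.

In the rigid generic fibre of $B_k$, consider the affinoid on which all $|y_i|\leq p^{-n}$. Let $U$ be its connected component through $z_0$, over a finite extension of $\Q_p$ containing the finite sets of Lemma \ref{transfer}. Then $U$ has pure dimension $e$ and is finite over a closed polydisc of dimension $e$. So it maps onto that polydisc, and contains a point $z_1$ at which all the $y_i$ vanish.

By Lemma \ref{transfer}, $b_j$ maps $U$ into a finite disjoint union of closed discs of radius $p^{-m}$. Since $U$ is connected, it maps into one of them. Hence $b_j(z_1)\equiv b_j(z_0)$ mod $p^m$ for all $j$. Thus $z_1$ defines a representation $\rho_1:G_\Q\to\GL_2(\aZp)$, unramified outside $S$, with
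\[
\rho_1\equiv\rho\otimes(\psi/\det\rho)^{1/2}\pmod{p^m}.
\]

The character $\chi^{1-k}\det\rho$ is unramified at $p$. By the choice of $n$, it is congruent mod $p^m$ to a character $\epsilon$ of finite order that is unramified outside $S\setminus\{p\}$. Put
\[
\rho_2=\rho_1\otimes(\chi^{k-1}\epsilon/\psi)^{1/2}.
\]
Then $\rho_2\equiv\rho$ mod $p^m$. As $z_1$ is a point of $B_k$, the representation $\rho_2$ is crystalline at $p$ with Hodge--Tate weights $(0,k-1)$.

For $p\geq5$, every odd irreducible two-dimensional $p$-adic representation of $G_\Q$ that is finitely ramified, and de Rham at $p$ with distinct weights, is modular up to twist. This is \cite[Theorem 1.0.4]{Pan}, which completes \cite{KiFM,Em,PaBM,HT}. So $\rho_2=\rho_f$ for a newform $f$ of weight $k$. By local-global compatibility the level of $f$ is divisible only by primes in $S\setminus\{p\}$, and it is $1$ if $S=\{p\}$.

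Finally, choose one newform in each of the finitely many classes of Proposition \ref{classes}, and let $k_0$ be the largest of their weights. A lift of the irreducible representation $\rhob$ is determined by its trace. So $\rho$ mod $p^m$ arises from one of the chosen forms. \qed

\section{Corollaries}

\subsection{Proof of corollaries}

In Corollary \ref{limit} one implication is clear. For the other, apply Theorem \ref{main} to $\rho$ mod $p^n$, for each $m$ in turn.

For Corollary \ref{finite}, there are finitely many odd semisimple $\rhob$ of level one \cite[Corollary 1.3]{Kh}. Each satisfies $(*)$, since $p\geq17$ and $\det\rhob$ is an odd power of $\omega$. By Proposition \ref{classes}, the systems $(a_\ell(f))_{\ell\neq p}$ have finitely many reductions mod $p^m$. So do the systems $(\ell^{k-1})_\ell$.

It remains to treat $a_p(f)$. We may assume that $k>2m+1$ and $v_p(a_p(f))<m$. Then $f$ has a $p$-stabilisation of slope less than $m$. The number of such slopes in weight $k$ is bounded independently of $k$ \cite{Wan}. Hence $a_p(f)$ has bounded degree over $\Q_p$, and lies in a fixed compact set. The Hecke recursions finish the proof. \qed

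\subsection{Quantitative refinements}\label{refine}

One would like to take $n=m$ in Theorem \ref{main}, but this is false. Let $p=144169$ and $k=24$. The two eigenforms of this weight have $a_2=540\pm12\sqrt p$. Their common residual representation $\rhob$ is defined over $\F_p$. It is irreducible, because $p$ does not divide the numerator $103\cdot2294797$ of the Bernoulli number $B_{24}$. Extend scalars along $\F_p\to\aZp/p$ to get $\rho$. By Fontaine--Laffaille theory $\rhob|_{G_{\Q_p}}$ has a crystalline lift of weight $24$ over $\Z_p$, so $\rho$ is crystalline of weight $24$. Its trace at $\mathrm{Frob}_2$ is $540$, which is congruent to neither eigenvalue modulo $p\aZp$.

Nor can the local condition be dropped. For irreducible $\rhob$ the presentation above gives $\dim A\geq3$. Proposition \ref{h} gives $\dim A/\varpi\leq2$, since $R/\varpi$ is a domain of dimension $3$. So $A$ has a component of positive relative dimension that is flat over $O$. Its points have infinitely many reductions mod $p^m$, and only finitely many of these arise from level one eigenforms.

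We have not obtained useful explicit values of $n$ and $k_0$.

\section{Some remarks}

Theorem \ref{main} has no hypothesis on $p$ or on $\rhob$ beyond those in Khare's theorem. Corollary \ref{finite} and Theorem \ref{levels} do have restrictions, and we do not prove the conjecture of \cite{KRW} in full. The lower bound on $p$ comes from (\ref{eta}): the degree $d$ of the relation in Lemma \ref{relation} must be well below half its depth $\nu$. For the smallest primes our count of strings does not give this.

Buzzard \cite{Bu} has asked whether the fields generated over $\Q_p$ by eigenforms of fixed level have bounded degree. This would imply the finiteness conjecture, and we do not settle it. Corollary \ref{finite} says that the level one eigenforms have compact closure, and a compact subset of $\Cp$ may contain elements of unbounded degree.

\begin{thebibliography}{99}

\bibitem{BBL} C.~Bao, J.~Bergdall and B.~Levin, \emph{On the distribution of modular points on deformation spaces}, arXiv:2612.50741.

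\bibitem{Br} C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$, I}, Compositio Math. 138 (2003).

\bibitem{Bu} K.~Buzzard, \emph{Questions about slopes of modular forms}, Ast\'erisque 298 (2005).

\bibitem{CP} M.~Camporino and A.~Pacetti, \emph{Congruences between modular forms modulo prime powers}, Rev. Mat. Iberoam. 34 (2018).

\bibitem{CEG} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v sk\=unas and S.~W.~Shin, \emph{Patching and the $p$-adic Langlands program for $\GL_2(\Q_p)$}, Compositio Math. 154 (2018).

\bibitem{CKW} I.~Chen, I.~Kiming and G.~Wiese, \emph{On modular Galois representations modulo prime powers}, Int. J. Number Theory 9 (2013).

\bibitem{CS} R.~Coleman and W.~Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem{Di} F.~Diamond, \emph{On deformation rings and Hecke rings}, Ann. of Math. 144 (1996).

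\bibitem{DP} L.~Dieulefait and A.~Pacetti, \emph{Serre's conjectures for $\Q(\sqrt{13})$}, arXiv:2610.38884.

\bibitem{Em} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.

\bibitem{HT} Y.~Hu and F.~Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{Ji} S.~Jitomirskaya, \emph{Metal-insulator transition for the almost Mathieu operator}, Ann. of Math. 150 (1999).

\bibitem{Kh} C.~Khare, \emph{On Serre's modularity conjecture for 2-dimensional mod $p$ representations of $G_\Q$ unramified outside $p$}, arXiv:math/0504080. We use the numbering of this version; see also Duke Math. J. 134 (2006).

\bibitem{KR} C.~Khare and R.~Ramakrishna, \emph{Lifting torsion Galois representations}, Forum Math. Sigma 3 (2015).

\bibitem{KW} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture, I and II}, Invent. Math. 178 (2009).

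\bibitem{KRW} I.~Kiming, N.~Rustom and G.~Wiese, \emph{On certain finiteness questions in the arithmetic of modular forms}, J. London Math. Soc. 94 (2016).

\bibitem{KiCDM} M.~Kisin, \emph{Modularity of 2-dimensional Galois representations}, in Current developments in mathematics 2005, International Press, 2007.

\bibitem{KiPST} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{KiFM} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).

\bibitem{LTXZ} R.~Liu, N.~X.~Truong, L.~Xiao and B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).

\bibitem{PaExt} V.~Pa\v sk\=unas, \emph{Extensions for supersingular representations of $\GL_2(\Q_p)$}, Ast\'erisque 331 (2010).

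\bibitem{PaIm} V.~Pa\v sk\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES 118 (2013).

\bibitem{PaBM} V.~Pa\v sk\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).

\bibitem{SW} C.~Skinner and A.~Wiles, \emph{Nearly ordinary deformations of irreducible residual representations}, Ann. Fac. Sci. Toulouse Math. 10 (2001).

\bibitem{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem{Wan} D.~Wan, \emph{Dimension variation of classical and $p$-adic modular forms}, Invent. Math. 133 (1998).

\bibitem{Wi} A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).

\end{thebibliography}

\end{document}
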